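\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{defn}[lem]{Definition}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Ent}{\mathrm{Ent}}

\title{On scalar-flat K\"ahler metrics on blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a symplectic form on a closed four-manifold is the K\"ahler form of a scalar-flat K\"ahler metric whenever $c_1\cdot[\omega]=0$ and $c_1$ is not torsion. On the blowup of the projective plane in very general points we determine all the classes containing such a metric, with no restriction on the sizes of the exceptional curves. We also prove that on the blowup of an irrational ruled surface in points of distinct fibers, existence is governed by parabolic stability, as suggested by LeBrun-Singer.
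\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler surface and let $\alpha$ be a K\"ahler class with $c_1(X)\cdot\alpha=0$. A constant scalar curvature K\"ahler (cscK) metric in $\alpha$ is then scalar-flat, and hence anti-self-dual. If $c_1(X)$ is torsion, such a metric always exists by Yau's theorem~\cite{Yau78}. Otherwise $X$ is rational or ruled~\cite{Yau74} and $c_1(X)^2<0$, so unless $X$ is a minimal ruled surface of genus at least two, it is a blowup. The question of which classes on these blowups contain a scalar-flat metric goes back to LeBrun~\cite{LeB91} and LeBrun-Singer~\cite{LS93}. It is one of the origins of the gluing theory for cscK and extremal metrics developed by Arezzo-Pacard~\cite{AP06,AP09}, Arezzo-Pacard-Singer~\cite{APS11} and Sz\'ekelyhidi~\cite{Sz12,Sz15}. That theory needs the exceptional curves to be small, whereas here they may have any size.

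Our first result says that once the complex structure is allowed to vary, the vanishing of the total scalar curvature is the only obstruction.

\begin{thm}\label{thm:main}
Let $(M,\omega)$ be a closed connected symplectic four-manifold such that $c_1\cdot[\omega]=0$ and $c_1$ is not torsion. Then there is an integrable complex structure $J$ compatible with $\omega$ for which the K\"ahler metric $\omega(\cdot,J\cdot)$ is scalar-flat.
\end{thm}

The second hypothesis cannot be dropped, since the Kodaira-Thurston manifold has $c_1=0$ and is not K\"ahler. We deduce Theorem~\ref{thm:main} from two more precise results, in which the complex structure is fixed. The first concerns rational surfaces.

\begin{thm}\label{thm:plane}
Let $X$ be the blowup of $\mathbf{P}^2$ in $N\geqslant10$ very general points. A class $\alpha\in H^2(X,\mathbf{R})$ contains a scalar-flat K\"ahler metric if and only if
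\[ c_1(X)\cdot\alpha=0,\qquad \alpha^2>0,\qquad \alpha\cdot E>0\ \text{ for every $(-1)$-curve } E.\]
\end{thm}

For instance, write $H$ for the class of a line and $E_i$ for the exceptional curves. The theorem applies to $H-\sum a_iE_i$ whenever the $a_i$ are positive, $\sum a_i=3$, $\sum a_i^2<1$, and no three of the $a_i$ add up to more than $1$. In particular it applies to $H-\frac{3}{N}\sum E_i$ for every $N\geqslant 10$.

The second result needs some notation. Let $\mathcal{E}$ be a rank two bundle over a curve $\Sigma$ of genus $g\geqslant1$, and let $X$ be the blowup of $\mathbf{P}(\mathcal{E})$ in $N\geqslant1$ points $p_1,\ldots,p_N$ lying in distinct fibers. Write $F$ for the class of a fiber. Given weights $a_1,\ldots,a_N\in(0,1)$, there is a unique class $\alpha$ with
\begin{equation}\label{eq:alpha}
\alpha\cdot F=1,\qquad \alpha\cdot E_i=a_i,\qquad c_1(X)\cdot\alpha=0,
\end{equation}
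and up to scale every K\"ahler class of total scalar curvature zero arises in this way. If $\sigma\subset X$ is a section, with image $\overline{\sigma}\subset\mathbf{P}(\mathcal{E})$, we set
\[ \mu(\sigma)=\overline{\sigma}^2+\sum_{p_i\notin\overline{\sigma}}a_i-\sum_{p_i\in\overline{\sigma}}a_i. \]
The points and weights make $\mathcal{E}$ a parabolic bundle, and it is stable in the sense of Mehta-Seshadri~\cite{MS80} exactly when $\mu(\sigma)>0$ for all $\sigma$.

\begin{thm}\label{thm:ruled}
Let $X$ and $\alpha$ be as above. If $g=1$, assume that no irreducible curve in $X$ is numerically equivalent to $-K_X$ (this is necessary for $\alpha$ to be K\"ahler).
\begin{enumerate}
\item[(i)] If the parabolic bundle is stable, then $\alpha$ contains a scalar-flat K\"ahler metric.
\item[(ii)] If $\alpha$ contains a scalar-flat K\"ahler metric and $X$ has no nonzero holomorphic vector field with zeros, then the parabolic bundle is stable.
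\end{enumerate}
\end{thm}

Let us describe what was known before. Burns-de Bartolomeis~\cite{BdB88} proved the analogue of Theorem~\ref{thm:ruled} for minimal ruled surfaces. LeBrun-Singer~\cite{LS93} settled the case when $X$ does have a vector field with zeros, using the explicit metrics of~\cite{LeB91}. There a metric exists exactly when the parabolic bundle is a sum of two line bundles of equal parabolic degree, and they suggested that parabolic stability should be the criterion in general. Theorem~\ref{thm:ruled} supplies the remaining case.

Kim-LeBrun-Pontecorvo~\cite{KLP97} found scalar-flat metrics on some blowup of every ruled surface. Rollin-Singer~\cite{RS05} constructed them on iterated blowups of parabolically stable ruled surfaces by resolving orbifolds, and so reached the optimal number of ten points for $\mathbf{P}^2$. The results of~\cite{AP06,AP09,APS11,Sz12,Sz15} and of Dervan-Sektnan~\cite{DS21} relate existence for small exceptional curves to GIT stability of the points. When $\mathcal{E}$ is trivial and $\sum a_i<4$, parabolic stability is just GIT stability of weighted points in $\mathbf{P}^1$, so Theorem~\ref{thm:ruled} shows what this condition turns into when the exceptional curves become large. Apart from the explicit metrics with symmetry, all of these constructions are perturbative, and each produces metrics only near a solution that is already known.

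We also obtain the list of underlying smooth manifolds.

\begin{cor}\label{cor:top}
A closed connected oriented four-manifold admits a scalar-flat K\"ahler metric which is not Ricci-flat if and only if it is the blowup in $N$ points of one of the following: $\mathbf{P}^2$, with $N\geqslant10$; an $S^2$-bundle over $T^2$, with $N\geqslant1$; an $S^2$-bundle over a surface of genus at least two, with $N\geqslant0$.
\end{cor}

Over $T^2$ the construction in~\cite{RS05} needs four points, and as far as we know the cases $N\leqslant3$ are new.

There is no gluing in our proofs. By the work of Chen-Cheng~\cite{CC21}, Li~\cite{Li22}, Boucksom-Jonsson~\cite{BJ23} and Mesquita-Piccione--Witt Nystr\"om~\cite{MW25}, a cscK metric exists if a certain invariant $\beta$ of finite collections of valuations is uniformly positive. The corresponding Yau-Tian-Donaldson correspondence has recently been completed, see~\cite{BJ25,DZ25,Tru26}, but as Tian-Zhang~\cite{TZ26} emphasize, such conditions remain hard to check on a given manifold. We check one by cutting the degeneration into slices. A collection of valuations determines a decreasing family of nef classes $P_\lambda\leqslant\alpha$ on a blowup $Y$ of $X$, and we show that
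\begin{equation}\label{eq:intro}
\alpha^2\,\beta\geqslant 2\int (K_Y+D_\lambda)\cdot P_\lambda\,d\lambda,
\end{equation}
where $D_\lambda$ is the reduced divisor formed by the support of $\alpha-P_\lambda$ and the exceptional curves. For a single divisor this is essentially the slope formula of Ross-Thomas~\cite{RT06}, see also Dervan-Legendre~\cite{DL23}. The integrand is non-negative when $K_Y+D_\lambda$ is effective. On a rational surface this happens as soon as $D_\lambda$ has an irrational component, and on a ruled surface it happens numerically as soon as $D_\lambda$ meets the general fiber twice. So only rational curves and sections are left to consider, and these are well understood. Uniformity comes from a separate estimate for the slices close to $\alpha$.

The paper is organized as follows. Section~\ref{sec:curves} collects the facts about curves that we need, and Section~\ref{sec:background} recalls the stability criterion. In Section~\ref{sec:main} we state the main technical proposition and derive the existence results from it. The proposition is proved in Section~\ref{sec:slicing}. In Section~\ref{sec:unstable} we prove part (ii) of Theorem~\ref{thm:ruled}.

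\section{Curves on rational and ruled surfaces}\label{sec:curves}

All surfaces are smooth and projective, and $\equiv$ denotes numerical equivalence. Curves are reduced and irreducible, and a curve is rational if its normalization is $\mathbf{P}^1$. On a rational or ruled surface $H^2(X,\mathbf{R})$ is spanned by divisors, and the K\"ahler cone is the ample cone. The following lemma is classical.

\begin{lem}\label{lem:adjoint}
Let $C$ be a reduced divisor on a surface $Y$. Then $K_Y+C$ is numerically equivalent to an effective divisor (possibly zero) in each of the following cases.
\begin{enumerate}
\item[(i)] $Y$ is rational, and $C$ is a curve with $p_a(C)\geqslant1$.
\item[(ii)] $Y$ maps onto a curve $\Sigma$ of genus $g\geqslant1$ with general fiber $F\cong\mathbf{P}^1$, every component of $C$ dominates $\Sigma$, and $C\cdot F\geqslant2$.
\end{enumerate}
\end{lem}
\begin{proof}
For any line bundle $\xi$ on $Y$, the adjunction sequence and Serre duality give
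\[ h^0(Y,K_Y(C)\otimes\xi)\geqslant h^1(C,\xi^{-1})-h^1(Y,\xi^{-1}). \]
In case (i) take $\xi$ trivial, so that the right hand side is $p_a(C)$. In case (ii) let $\xi$ be pulled back from a line bundle of degree zero on $\Sigma$. The right hand side is then at least $h^1(\widetilde{C},\xi^{-1})-h^1(\Sigma,\xi^{-1})$, where $\widetilde{C}$ is the normalization. For trivial $\xi$ this is positive by the Riemann-Hurwitz formula, unless $g=1$ and $\widetilde{C}\to\Sigma$ is a connected unramified cover. In that case the cover is an isogeny of degree at least two. We choose $\xi$ nontrivial on $\Sigma$ but trivial on $\widetilde{C}$, and the difference equals $1$.
\end{proof}

The specialization argument in the next lemma is due to de Fernex~\cite{dF05}.

\begin{lem}\label{lem:rational}
On the blowup $X$ of $\mathbf{P}^2$ in $N\geqslant10$ very general points, $|-K_X|$ is empty, and every rational curve $C$ satisfies $K_X\cdot C<0$.
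\end{lem}
\begin{proof}
There is no cubic through ten general points, which gives the first statement. For the second, choose distinct points $p_i$ on a smooth cubic so that the $p_i$ and the hyperplane class are linearly independent in the Picard group of the cubic. Let $X_0$ be the blowup in these points, and let $Z\in|-K_{X_0}|$ be the strict transform of the cubic. The restriction $\mathrm{Pic}(X_0)\to\mathrm{Pic}(Z)$ is injective, so every curve in $X_0$ meets $Z$. A rational curve is different from $Z$, so it has negative intersection with $K_{X_0}$.

Now fix a class $\gamma\neq0$ with $K\cdot\gamma\geqslant0$. The configurations of distinct points whose blowup admits a genus zero stable map of class $\gamma$ form a Zariski closed set, because the relative moduli space of stable maps is proper. This set does not contain the configuration above, since the image of such a map is a sum of rational curves. A very general configuration avoids all of these countably many sets.
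\end{proof}

Next let $X$ and $\alpha$ be as in Theorem~\ref{thm:ruled}, and let $\sigma$ be a section. Each singular fiber is a union of two $(-1)$-curves. Call them $e_i$ and $e_i'$, where $e_i$ is the one meeting $\sigma$, and put $w_i=\alpha\cdot e_i'$. Then $w_i$ equals $a_i$ or $1-a_i$, and
\begin{equation}\label{eq:mu}
\mu(\sigma)=\sigma^2+\sum_i w_i.
\end{equation}
Intersecting with the basis $\sigma,F,e_i'$ shows that
\[ K_X\equiv-2\sigma+(2g-2+\sigma^2)F+\sum e_i',\qquad \alpha\equiv\sigma+(\alpha\cdot\sigma-\sigma^2)F-\sum w_ie_i'. \]
Since $K_X\cdot\alpha=0$, it follows that
\begin{equation}\label{eq:area}
\alpha\cdot\sigma=g-1+\tfrac12\mu(\sigma),\qquad \alpha^2=2g-2+\sum a_i(1-a_i)>0.
\end{equation}

\begin{lem}\label{lem:generic}
Let $\xi$ be a non-torsion line bundle of degree zero on $\Sigma$, and let $X$ be the blowup of $\mathbf{P}(\mathcal{O}\oplus\xi)$ in $N\geqslant1$ very general points. Then the parabolic bundle is stable for all weights, and no curve in $X$ is numerically equivalent to $-K_X$ if $g=1$.
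\end{lem}
\begin{proof}
Let $\sigma_0\equiv\sigma_\infty$ be the two sections of $\mathbf{P}(\mathcal{O}\oplus\xi)$ given by the splitting. Any other curve in the class of a multiple of $\sigma_0$ would be disjoint from both. The pullback of $\xi$ to its normalization would then be trivial, so $\xi$ would be torsion. Thus there is no such curve. When $g=1$ the anticanonical class of $\mathbf{P}(\mathcal{O}\oplus\xi)$ is $2\sigma_0$, and the second statement follows.

The bundle $\mathcal{O}\oplus\xi$ is semistable, so a section $\overline{\sigma}$ has $s=\overline{\sigma}^2\geqslant0$. If $s=0$, then $\overline{\sigma}$ is $\sigma_0$ or $\sigma_\infty$ and its normal bundle is nontrivial. Since $g\geqslant1$, in all cases the normal bundle has at most $s$ independent sections. So the sections with self-intersection $s$ form countably many families of dimension at most $s$, and each of them passes through at most $s$ of a set of very general points. Hence $\sigma^2\geqslant0$ for every section of $X$, and $\mu(\sigma)>0$ by~\eqref{eq:mu}.
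\end{proof}

We now check that the classes in our theorems are K\"ahler.

\begin{lem}\label{lem:null}
Let $b$ be a nef class on a surface $X$ which is not ample, with $b^2>0$ and $K_X\cdot b\leqslant0$. Suppose that every curve $C$ with $b\cdot C=0$ has $p_a(C)\geqslant1$, and that $K_X+C$ is numerically equivalent to an effective divisor. Then $X$ contains a curve $C\equiv-K_X$.
\end{lem}
\begin{proof}
By the Nakai-Moishezon criterion for real classes (see~\cite{Laz04}) there are curves orthogonal to $b$. By the Hodge index theorem they form a finite set $C_1,\ldots,C_r$ with negative definite intersection matrix, and adjunction gives $K_X\cdot C_j>0$. Let $G\equiv K_X+C_1$ be effective. We have $G\cdot b\leqslant0$, so $G$ is supported on the $C_j$, and we can write $C_1-G=\sum m_jC_j$. This divisor represents $-K_X$, so it is negative on every $C_j$, and therefore all the $m_j$ are positive. As $G$ is effective, this forces $r=1$ and $m_1\leqslant1$. Finally
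\[ 0\leqslant(K_X+C_1)\cdot C_1=(1-m_1)C_1^2 \]
gives $m_1=1$.
\end{proof}

\begin{prop}\label{prop:ample}
A class $\alpha$ satisfying the three conditions of Theorem~\ref{thm:plane} is ample. So is the class $\alpha$ in part (i) of Theorem~\ref{thm:ruled}.
\end{prop}
\begin{proof}
In the first case the nef class $H-E_1$ is a sum of two $(-1)$-curves, so it is positive on $\alpha$. Hence $\alpha$ lies in the component of $\{x^2>0\}$ containing the ample cone. For small $\epsilon>0$ the class $H-\epsilon\sum E_i$ is ample and negative on $K_X$. If $\alpha$ is not ample, the segment joining these two classes contains a nef class $b$ which is not ample. We have $b^2>0$ and $K_X\cdot b\leqslant0$, and $b$ is positive on $(-1)$-curves. A curve orthogonal to $b$ has negative self-intersection, so if it were rational, it would be a $(-1)$-curve by Lemma~\ref{lem:rational}. It is therefore irrational, and Lemmas~\ref{lem:adjoint} and~\ref{lem:null} produce an anticanonical curve. This contradicts Lemma~\ref{lem:rational}.

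In the second case $\alpha$ is positive on curves in fibers, so $\alpha+tF$ is ample for large $t$. If $\alpha$ is not ample, then $b=\alpha+tF$ is nef but not ample for some $t\geqslant0$. We have $b^2>0$ and $K_X\cdot b=-2t$. By~\eqref{eq:area} and stability, $b$ is positive on sections as well, so a curve $C$ orthogonal to $b$ has $C\cdot F\geqslant2$ and $p_a(C)\geqslant g$. Lemmas~\ref{lem:adjoint} and~\ref{lem:null} give a curve $C\equiv-K_X$. It dominates $\Sigma$ and has arithmetic genus one, so $g=1$, and this case was excluded.
\end{proof}

\section{Background on K-stability}\label{sec:background}

\subsection{Zariski decompositions}
A big class $x$ on a surface $Y$ has a Zariski decomposition $x=P+N$. Here $P$ is nef, and $N$ is the smallest effective $\mathbf{R}$-divisor for which $x-N$ is nef. The components of $N$ are orthogonal to $P$ and have negative definite intersection matrix, and $\vol(x)=P^2$. The volume is locally Lipschitz on the N\'eron-Severi space, it vanishes outside the big cone, and it does not decrease when an effective class is added. On the big cone it is differentiable, with
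\begin{equation}\label{eq:dvol}
\frac{d}{ds}\Big|_{s=0}\vol(x+sy)=2P\cdot y.
\end{equation}
For these facts see~\cite{BKS04,BFJ09,Laz04}.

\subsection{The valuative criterion}
Let $\pi:Y\to X$ be a birational morphism of surfaces. We use the same symbol for a class on $X$ and for its pullback. The log discrepancy of a curve $E\subset Y$ is
\[ A(E)=1+\ord_E(K_Y-\pi^*K_X)\geqslant 1. \]
A \emph{divisorial measure} is a probability measure $\nu=\sum_{i=0}^k m_i\delta_{v_i}$, where $v_0$ is the trivial valuation, and $v_i=c_i\,\ord_{F_i}$ for $i\geqslant1$ are distinct valuations given by rational numbers $c_i>0$ and curves $F_i$ on some $Y$. We assume that $m_i>0$ for $i\geqslant1$. The entropy of $\nu$ is
\[ \Ent(\nu)=\sum_{i\geqslant1}m_ic_iA(F_i). \]
Given real numbers $t=(t_0,\ldots,t_k)$ and $\lambda$, let $\Gamma_\lambda$ be the smallest effective $\mathbf{R}$-divisor on $Y$ whose coefficient along $F_i$ is at least $(\lambda-t_i)/c_i$ for each $i\geqslant1$. If $m_0=0$, we take $t_0=+\infty$ and leave it out of all sums. For an ample class $\alpha$, and any $\lambda_0\leqslant\min t_i$, set
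\[ S_\alpha(t)=\lambda_0+\frac{1}{\alpha^2}\int_{\lambda_0}^{t_0}\vol(\alpha-\Gamma_\lambda)\,d\lambda. \]
This is the mean weight of the filtration $\min_i(v_i+t_i)$. The energy and the $\beta$-invariant of $\nu$ are
\begin{equation}\label{eq:beta}
\begin{aligned}
\Vert\nu\Vert_\alpha&=\sup_t\Big(S_\alpha(t)-\sum_i m_it_i\Big),\\
\beta_\alpha(\nu)&=\Ent(\nu)+\frac{d}{ds}\Big|_{s=0}\Vert\nu\Vert_{\alpha+sK_X}.
\end{aligned}
\end{equation}
The derivative exists by~\cite{BJ23}. All the analysis that our existence proofs use is contained in the following theorem.

\begin{thm}\label{thm:criterion}
Let $\alpha$ be an ample real class on $X$. If there is a $\delta>0$ such that $\beta_\alpha(\nu)\geqslant\delta\Vert\nu\Vert_\alpha$ for every divisorial measure $\nu$, then $\alpha$ contains a cscK metric.
\end{thm}

For rational $\alpha$, Boucksom-Jonsson~\cite{BJ23} showed that the hypothesis is equivalent to uniform K-stability for filtrations. Li~\cite{Li22} showed that this makes the K-energy coercive, and Chen-Cheng~\cite{CC21} showed that coercivity gives a cscK metric. The extension to arbitrary K\"ahler classes is due to Mesquita-Piccione--Witt Nystr\"om~\cite{MW25}.

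\section{The main argument}\label{sec:main}

In this section and the next, $\alpha$ is an ample class on a surface $X$ with $K_X\cdot\alpha=0$.

\begin{defn}\label{def:slicing}
A \emph{slicing} of $\alpha$ consists of a birational morphism $\pi:Y\to X$, a number $T\in\mathbf{R}$, and effective $\mathbf{R}$-divisors $\Delta_\lambda$ on $Y$ for $\lambda<T$, supported on a fixed finite set of curves, such that
\begin{enumerate}
\item[(i)] the coefficients of $\Delta_\lambda$ are convex in $\lambda$, and vanish for $\lambda\ll0$;
\item[(ii)] the class $P_\lambda=\alpha-\Delta_\lambda$ is nef and big.
\end{enumerate}
We let $D_\lambda$ be the reduced divisor whose components are those of $\Delta_\lambda$ together with all the $\pi$-exceptional curves, and we define
\[ q(\lambda)=(K_Y+D_\lambda)\cdot P_\lambda. \]
\end{defn}

By (i) the coefficients of $\Delta_\lambda$ are continuous and non-decreasing. Since $K_X\cdot\alpha=0$, the definition of the log discrepancy gives
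\begin{equation}\label{eq:q}
q(\lambda)=K_X\cdot P_\lambda+\sum_{E\subset D_\lambda}A(E)\,E\cdot P_\lambda\ \geqslant\ K_X\cdot P_\lambda=-K_X\cdot\pi_*\Delta_\lambda.
\end{equation}
The next proposition is proved in Section~\ref{sec:slicing}.

\begin{prop}\label{prop:slicing}
Suppose that there is a constant $c>0$ with the following property. For every slicing of $\alpha$ there is a bounded, possibly empty, interval $I\subset(-\infty,T)$ such that $q\geqslant0$ outside $I$, and
\[ \int_Iq(\lambda)\,d\lambda\geqslant c|I|. \]
Then $\alpha$ contains a scalar-flat K\"ahler metric.
\end{prop}

Assuming this, we prove the existence results.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The three conditions are clearly necessary. If they hold, then $\alpha$ is ample by Proposition~\ref{prop:ample}. We claim that $q\geqslant0$ for every slicing, so that Proposition~\ref{prop:slicing} applies with $I$ empty.

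If $\Delta_\lambda$ has an irrational component $C$, then since $P_\lambda$ is nef, Lemma~\ref{lem:adjoint} gives
\[ q(\lambda)\geqslant(K_Y+C)\cdot P_\lambda\geqslant0. \]
Otherwise $\pi_*\Delta_\lambda$ is a non-negative combination of rational curves, and $q(\lambda)\geqslant0$ by~\eqref{eq:q} and Lemma~\ref{lem:rational}.
\end{proof}

The same proof applies to any K\"ahler class with $c_1\cdot\alpha=0$ on any rational surface which has no rational curve $C$ with $K_X\cdot C>0$.

\begin{proof}[Proof of Theorem~\ref{thm:ruled} (i)]
The class $\alpha$ is ample by Proposition~\ref{prop:ample}. By~\eqref{eq:mu} the numbers $\mu(\sigma)$ lie in finitely many cosets of $\mathbf{Z}$. They are positive, so
\[ c=\tfrac12\inf_\sigma\mu(\sigma)>0. \]
Consider a slicing. The integer $D_\lambda\cdot F$ is non-decreasing in $\lambda$ and vanishes for $\lambda\ll0$. Let $I$ be the interval on which it equals $1$.

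If $D_\lambda\cdot F=0$, then $\pi_*\Delta_\lambda$ is supported in fibers. Every curve in a fiber is negative on $K_X$, so $q(\lambda)\geqslant0$ by~\eqref{eq:q}. If $D_\lambda\cdot F\geqslant2$, we apply Lemma~\ref{lem:adjoint} to the union $C$ of the components of $D_\lambda$ dominating $\Sigma$, and we get $q(\lambda)\geqslant(K_Y+C)\cdot P_\lambda\geqslant0$.

For $\lambda\in I$ we can write
\[ \pi_*\Delta_\lambda=x(\lambda)\sigma+W_\lambda, \]
where $\sigma$ is a section independent of $\lambda$, and $W_\lambda$ is effective and supported in fibers. As $\sigma$ is smooth, we have $\ord_E(\pi^*\sigma)\leqslant A(E)$ for every curve $E\subset Y$, which means that $K_Y+D_\lambda-\pi^*(K_X+\sigma)$ is effective. A curve $\Theta$ in a fiber of $X$ has $K_X\cdot\Theta\leqslant-1$ and $\sigma\cdot\Theta\leqslant1$, so $(K_X+\sigma)\cdot W_\lambda\leqslant0$. Using adjunction and~\eqref{eq:area}, we find
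\begin{equation}\label{eq:section}
\begin{aligned}
q(\lambda)&\geqslant(K_X+\sigma)\cdot(\alpha-x(\lambda)\sigma-W_\lambda)\\
&\geqslant\alpha\cdot\sigma-(2g-2)x(\lambda)\\
&=\tfrac12\mu(\sigma)+(2g-2)\big(\tfrac12-x(\lambda)\big).
\end{aligned}
\end{equation}
The function $x$ is convex, and it tends to zero at the left endpoint of $I$. Also $x(\lambda)=1-P_\lambda\cdot F\leqslant1$ on $I$. Its mean over $I$ is therefore at most $1/2$. Since $g\geqslant1$, integrating~\eqref{eq:section} gives $\int_Iq\geqslant c|I|$, and Proposition~\ref{prop:slicing} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use three facts from symplectic topology.
\begin{enumerate}
\item[(a)] A closed symplectic four-manifold with $c_1\cdot[\omega]>0$ is diffeomorphic, preserving orientation, to a rational or ruled surface (Liu~\cite{Liu96}, Ohta-Ono~\cite{OO96}).
\item[(b)] On a rational or ruled surface, any symplectic form inducing the complex orientation can be pulled back by a diffeomorphism to one that is deformation equivalent to a K\"ahler form (Lalonde-McDuff~\cite{LM96}, Li-Liu~\cite{LL95,LL01}).
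\item[(c)] On such a surface, a form deformation equivalent to a K\"ahler form is positive on $(-1)$-curves, and two such forms in the same cohomology class are isotopic (McDuff~\cite{McD90,McD98}).
\end{enumerate}
Since $c_1\neq0$ in real cohomology, a small perturbation of $\omega$ is symplectic and pairs positively with $c_1$. By (a), $M$ is diffeomorphic to a rational or ruled surface. In particular $b^+=1$, and as $c_1$ is nonzero and orthogonal to $[\omega]$, we have $c_1^2<0$. So $M$ is one of the manifolds listed in Corollary~\ref{cor:top}.

We choose a complex surface $X$ diffeomorphic to $M$ as follows. In the rational case $X$ is as in Theorem~\ref{thm:plane}. In the non-minimal irrational case it is as in Lemma~\ref{lem:generic}. In the minimal case $X=\mathbf{P}(\mathcal{E})$, with $\mathcal{E}$ stable and of the appropriate degree mod $2$.

By (b) we can assume that $\omega$ is a form on $X$ deformation equivalent to a K\"ahler form. Then $\alpha=[\omega]$ satisfies $c_1(X)\cdot\alpha=0$, it lies in the component of $\{x^2>0\}$ containing the K\"ahler cone, and by (c) it is positive on $(-1)$-curves. In the rational case $\alpha$ contains a scalar-flat K\"ahler form $\omega'$ by Theorem~\ref{thm:plane}. In the non-minimal irrational case $\alpha$ is positive on both $E_i$ and $F-E_i$, so after scaling it has the form~\eqref{eq:alpha}. We then get $\omega'$ from Lemma~\ref{lem:generic} and Theorem~\ref{thm:ruled} (i). In the minimal case the Narasimhan-Seshadri theorem gives a locally symmetric K\"ahler form $\omega'\in\alpha$, see~\cite{BdB88}, and it is scalar-flat because $c_1(X)\cdot\alpha=0$.

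By (c) and Moser's argument there is a diffeomorphism $f$ with $f^*\omega'=\omega$. We take $J$ to be the pullback under $f$ of the complex structure of $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
A scalar-flat K\"ahler metric is Ricci-flat exactly when $c_1$ is torsion. If $c_1$ is not torsion, the preceding proof shows that the manifold is in the list. Conversely, on each manifold in the list the surface $X$ chosen in that proof has a scalar-flat metric. For this we take $\alpha=H-\frac3N\sum E_i$ in the rational case, and the class given by~\eqref{eq:alpha} otherwise.
\end{proof}

\section{The slicing argument}\label{sec:slicing}

Here we prove Proposition~\ref{prop:slicing}. Write $V=\alpha^2$. We fix a very ample class $B$ on $X$, and positive constants $\epsilon,C_1,C_2$ such that $\alpha-\epsilon B$ and $C_2\alpha-K_X$ are nef and $C_1=\alpha\cdot B$. All constants below depend only on these choices, on $(X,\alpha)$, and on the constant $c$ in the proposition. In particular they do not depend on $Y$.

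\subsection{A volume estimate}

\begin{lem}\label{lem:izumi}
Let $E$ be a curve on $Y$, and suppose that $\alpha-rA(E)E$ is big for some $r\geqslant0$. Then $r\leqslant C_1$, and
\[ \vol\big(\alpha-rA(E)E\big)\leqslant V-\min(r,\epsilon)^2. \]
\end{lem}
\begin{proof}
Choose a point $z\in\pi(E)$, and let $E_z$ be the exceptional curve of the blowup of $X$ at $z$. The log canonical threshold at $z$ of a local function $f$ is at least $1/\mathrm{mult}_zf$, so
\[ \ord_E(f)\leqslant A(E)\,\mathrm{mult}_z(f). \]
Applying this to sections of line bundles, we get
\[ \vol(\alpha-rA(E)E)\leqslant\vol(\alpha-rE_z) \]
when $\alpha$ and $r$ are rational, and by continuity in general. In particular $\alpha-rE_z$ is big. The class $B-E_z$ is nef, and intersecting with it gives $r\leqslant C_1$. For $r'=\min(r,\epsilon)$ the class
\[ \alpha-r'E_z=(\alpha-r'B)+r'(B-E_z) \]
is nef, so $\vol(\alpha-rE_z)\leqslant\vol(\alpha-r'E_z)=V-r'^2$.
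\end{proof}

\subsection{Slices close to $\alpha$}
For a slicing, we measure the distance from $P_\lambda$ to $\alpha$ by
\[ \eta(\lambda)=V-P_\lambda^2=\Delta_\lambda\cdot\alpha+\Delta_\lambda\cdot P_\lambda. \]
Both terms on the right are non-negative, so
\begin{equation}\label{eq:KP}
K_X\cdot P_\lambda=-K_X\cdot\Delta_\lambda\geqslant-C_2\,\alpha\cdot\Delta_\lambda\geqslant-C_2\,\eta(\lambda).
\end{equation}
When $\eta$ is small, the log discrepancies in~\eqref{eq:q} outweigh this term.

\begin{lem}\label{lem:near}
There is an $\eta_0\in(0,V)$ such that for every slicing, $q(\lambda)\geqslant\eta(\lambda)$ whenever $\eta(\lambda)\leqslant\eta_0$.
\end{lem}
\begin{proof}
We drop $\lambda$ from the notation and assume that $\eta<\min(\epsilon^2,V/2)$. If $E$ has coefficient $d_E$ in $\Delta$, then $\vol(\alpha-d_EE)\geqslant P^2=V-\eta$. By Lemma~\ref{lem:izumi} we get $d_E\leqslant\sqrt{\eta}\,A(E)$. If $\eta=0$, then $\Delta=0$ and $q=0$. Otherwise
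\[ \sum_{E\subset D}A(E)\,E\cdot P\geqslant\eta^{-1/2}\,\Delta\cdot P. \]
By the Hodge index theorem, $\Delta^2\leqslant(\Delta\cdot\alpha)^2/V\leqslant\frac12\Delta\cdot\alpha$. Hence
\[ \Delta\cdot P=\Delta\cdot\alpha-\Delta^2\geqslant\tfrac12\Delta\cdot\alpha, \]
and so $\Delta\cdot P\geqslant\eta/3$. Combining this with~\eqref{eq:q} and~\eqref{eq:KP} gives
\[ q\geqslant\tfrac13\sqrt{\eta}-C_2\eta, \]
which is at least $\eta$ when $\eta$ is small enough.
\end{proof}

By convexity, these slices account for a definite fraction of the integral of $\eta$.

\begin{lem}\label{lem:convex}
There is a constant $C_3$ such that for every slicing
\[ \int_{-\infty}^T\eta\,d\lambda\leqslant C_3\int_{\{\eta\leqslant\eta_0\}}\eta\,d\lambda. \]
\end{lem}
\begin{proof}
Let $u(\lambda)=\sqrt{V}-(P_\lambda^2)^{1/2}$. If $\lambda$ is a convex combination of $\lambda'$ and $\lambda''$, then $P_\lambda$ exceeds the same combination of $P_{\lambda'}$ and $P_{\lambda''}$ by an effective divisor. By the Hodge index theorem it follows that $u$ is convex. It is also non-decreasing, it takes values in $[0,\sqrt{V}]$, and
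\[ \sqrt{V}\,u\leqslant\eta\leqslant2\sqrt{V}\,u. \]
The set $\{\eta\leqslant\eta_0\}$ equals $\{u\leqslant u_0\}$, where $u_0=\sqrt{V}-\sqrt{V-\eta_0}$. So it is enough to prove the estimate for $u$ in place of $\eta$.

We may assume that $u(\lambda_*)=u_0$ for some $\lambda_*<T$, since otherwise there is nothing to prove. Let $\rho>0$ be a subgradient of $u$ at $\lambda_*$, so that $u(\lambda)\geqslant u_0+\rho(\lambda-\lambda_*)$. Then $T-\lambda_*\leqslant\sqrt{V}/\rho$, and
\[ \int_{\lambda_*}^Tu\,d\lambda\leqslant\frac{V}{\rho},\qquad \int_{-\infty}^{\lambda_*}u\,d\lambda\geqslant\frac{u_0^2}{2\rho}. \]
The ratio of these integrals is at most $2V/u_0^2$.
\end{proof}

\subsection{The slicing of a divisorial measure}
The following is the precise form of~\eqref{eq:intro}.

\begin{lem}\label{lem:measure}
Let $\nu$ be a divisorial measure other than $\delta_{v_0}$. Then $\Vert\nu\Vert_\alpha\leqslant C_1\Ent(\nu)$, and there is a slicing of $\alpha$ for which
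\begin{equation}\label{eq:chain}
V\beta_\alpha(\nu)\geqslant V\,\Ent(\nu)+2\int_{-\infty}^TK_X\cdot P_\lambda\,d\lambda\geqslant2\int_{-\infty}^Tq(\lambda)\,d\lambda.
\end{equation}
\end{lem}
\begin{proof}
For a given $t$, let $T$ be the supremum of those $\lambda<t_0$ for which $\alpha-\Gamma_\lambda$ is big. Then $S_\alpha(t)\leqslant T\leqslant t_0$, and Lemma~\ref{lem:izumi} shows that
\[ T\leqslant t_i+C_1c_iA(F_i)\qquad\text{for }i\geqslant1. \]
Averaging these inequalities with the weights $m_i$ gives $\Vert\nu\Vert_\alpha\leqslant C_1\Ent(\nu)$. They also show that $S_\alpha(t)-\min t_i$ is bounded above. The continuous function $S_\alpha(t)-\sum m_it_i$ is unchanged when a constant is added to all the $t_i$, and it therefore tends to $-\infty$ as $\max t_i-\min t_i\to\infty$. (Here $t_0$ is omitted if $m_0=0$.) So it attains its supremum, and from now on $t$ is a maximum point.

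For $\lambda<T$ let $\alpha-\Gamma_\lambda=P_\lambda+N_\lambda$ be the Zariski decomposition, and set
\[ \Delta_\lambda=\Gamma_\lambda+N_\lambda. \]
This is the smallest divisor $\Delta\geqslant\Gamma_\lambda$ for which $\alpha-\Delta$ is nef. The coefficients of $\Gamma_\lambda$ are convex in $\lambda$ and vanish for $\lambda\ll0$, so by minimality the same holds for $\Delta_\lambda$. The supports of the $\Delta_\lambda$ increase with $\lambda$, and the number of components of $N_\lambda$ is bounded by the Picard number of $Y$. So only finitely many curves occur, and we have a slicing.

To prove the first inequality in~\eqref{eq:chain}, note that $(\alpha+sK_X)^2=V+s^2K_X^2$. Using our fixed $t$ in~\eqref{eq:beta}, we get for small $s$
\[ \Vert\nu\Vert_{\alpha+sK_X}\geqslant\lambda_0+\frac{1}{V+s^2K_X^2}\int_{\lambda_0}^T\vol(\alpha+sK_X-\Gamma_\lambda)\,d\lambda-\sum_i m_it_i, \]
with equality at $s=0$. We compare the right derivatives at $s=0$. By~\eqref{eq:dvol} and dominated convergence the derivative of the right hand side is $2V^{-1}\int_{\lambda_0}^TK_X\cdot P_\lambda\,d\lambda$. The integrand vanishes for $\lambda<\lambda_0$, so the first inequality follows.

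For the second inequality we vary $t$. For $i\geqslant1$ let $I_i$ be the set of $\lambda<T$ for which $(\lambda-t_i)/c_i$ is positive, and is strictly larger than $(\lambda-t_j)/c_j$ for every other $j$ with $F_j=F_i$. Increase $t_i$ by $h>0$. This does not increase any $\Gamma_\lambda$, and for $\lambda\in I_i$ and $h$ small it replaces $\Gamma_\lambda$ by $\Gamma_\lambda-(h/c_i)F_i$. Since $t$ is a maximum point, $S_\alpha$ grows by at most $m_ih$. By~\eqref{eq:dvol} and Fatou's lemma we obtain
\begin{equation}\label{eq:mass}
Vm_ic_i\geqslant2\int_{I_i}F_i\cdot P_\lambda\,d\lambda.
\end{equation}
Distinct valuations with the same $F_i$ have distinct $c_i$. So for all but finitely many $\lambda$, each component of $\Gamma_\lambda$ equals $F_i$ for exactly one $i$ with $\lambda\in I_i$. Multiplying~\eqref{eq:mass} by $A(F_i)$ and summing, we find
\[ V\,\Ent(\nu)\geqslant2\int_{-\infty}^T\sum_{E\subset\Gamma_\lambda}A(E)\,E\cdot P_\lambda\,d\lambda. \]
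In view of~\eqref{eq:q}, it remains to check that $E\cdot P_\lambda=0$ for the other components $E$ of $D_\lambda$. This is clear if $E\subset N_\lambda$. Otherwise $E$ is exceptional and is not a component of $\Delta_\lambda$, and then
\[ 0\leqslant E\cdot P_\lambda=-E\cdot\Delta_\lambda\leqslant0. \qedhere \]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:slicing}}
We verify the hypothesis of Theorem~\ref{thm:criterion}. For $\nu=\delta_{v_0}$ both sides vanish. For any other $\nu$, take the slicing from Lemma~\ref{lem:measure} and the interval $I$ provided by the assumption, and let $U=\{\eta\leqslant\eta_0\}$. Outside $I$ we have $q\geqslant0$, and on $U$ we have $q\geqslant\eta$ by Lemma~\ref{lem:near}. Since $\eta\leqslant V$, Lemma~\ref{lem:convex} gives
\[ \int_{-\infty}^Tq\geqslant\int_{U\setminus I}\eta+c|I|\geqslant\min\Big(1,\frac{c}{V}\Big)\int_U\eta\geqslant\delta_1\int_{-\infty}^T\eta, \]
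where $\delta_1=C_3^{-1}\min(1,c/V)$. By~\eqref{eq:chain} it follows that
\[ V\beta_\alpha(\nu)\geqslant2\delta_1\int_{-\infty}^T\eta. \]
The first inequality in~\eqref{eq:chain}, together with~\eqref{eq:KP}, now yields
\[ V\,\Ent(\nu)\leqslant V\beta_\alpha(\nu)+2C_2\int_{-\infty}^T\eta\leqslant\Big(1+\frac{C_2}{\delta_1}\Big)V\beta_\alpha(\nu). \]
Hence $\Vert\nu\Vert_\alpha\leqslant C_1(1+C_2/\delta_1)\,\beta_\alpha(\nu)$, with a constant independent of $\nu$. By Theorem~\ref{thm:criterion} the class $\alpha$ contains a cscK metric, and this metric is scalar-flat because $K_X\cdot\alpha=0$. \qed

\section{Unstable blowups}\label{sec:unstable}

We finish by proving part (ii) of Theorem~\ref{thm:ruled}. The idea is to degenerate $X$ to a surface with a $\mathbf{C}^*$-action. The Futaki invariant of this surface was computed in~\cite{LS93}, but we include the short calculation since we need its sign.

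\begin{proof}[Proof of Theorem~\ref{thm:ruled} (ii)]
Suppose that $\alpha$ contains a scalar-flat metric, and that $\mu(\sigma)\leqslant0$ for some section $\sigma$. Since $X$ has no vector fields with zeros, the cscK classes form an open set by LeBrun-Simanca~\cite{LS94}. So by~\eqref{eq:mu} we can perturb the weights, keeping~\eqref{eq:alpha}, and assume that $\alpha$ is rational and $\mu(\sigma)<0$.

Contracting the curves $e_i'$ presents $X$ as the blowup of a ruled surface $\mathbf{P}(\mathcal{E}')$ in points not lying on $\sigma$. The section $\sigma$ exhibits $\mathcal{E}'$ as an extension of line bundles. Scaling the extension class gives a $\mathbf{C}^*$-equivariant degeneration to a split ruled surface, in which $\sigma$ is preserved and the points tend to the complementary section. Blowing up the closures of their orbits, we obtain a smooth equivariant family over $\mathbf{C}$ with general fiber $X$. Its central fiber $X_0$ has two disjoint fixed sections, $\sigma$ and
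\[ \sigma_\infty\equiv\sigma-\sigma^2F-\sum e_i'. \]
The class $\alpha$ extends over the family, and by~\eqref{eq:mu} and~\eqref{eq:area}
\[ \alpha\cdot\sigma_\infty=g-1-\tfrac12\mu(\sigma)>0. \]
The cone of curves of $X_0$ is generated by invariant curves, and so by $\sigma$, $\sigma_\infty$ and the $e_i,e_i'$. Hence $\alpha$ is ample on $X_0$, and we have a test-configuration for $(X,\alpha)$. The weight of an eigensection of $k\alpha$ on $X_0$ is its order of vanishing along $\sigma$.

Let $k$ be large and divisible. For $0\leqslant j\leqslant k$, the sections of weight $j$ are the sections of a line bundle on $\Sigma$ of degree $kp(j/k)$, where
\[ p(x)=\alpha\cdot\sigma-x\sigma^2-\sum_i\max(x-1+w_i,0). \]
The function $p$ is concave, with $p(0)=\alpha\cdot\sigma$ and $p(1)=\alpha\cdot\sigma_\infty$, so it is positive on $[0,1]$. The weight $j$ space therefore has dimension $kp(j/k)+1-g$. Summing over $j$ with the trapezoidal rule, the dimension and the total weight of $H^0(X_0,k\alpha)$ are
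\[ \begin{aligned}
&k^2\int_0^1p\,dx+k\Big(\frac{p(0)+p(1)}{2}+1-g\Big)+O(1),\\
&k^3\int_0^1xp\,dx+k^2\,\frac{p(1)+1-g}{2}+O(k).
\end{aligned} \]
The coefficient of $k$ in the first line vanishes. So the Donaldson-Futaki invariant is a positive multiple of minus the coefficient of $k^2$ in the second line, which is
\[ -\frac{p(1)+1-g}{2}=\frac{\mu(\sigma)}{4}<0. \]
This contradicts Donaldson's theorem~\cite{Don05} that a polarized manifold with a cscK metric is K-semistable.
\end{proof}

\end{document}
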